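\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\epsilon}{\varepsilon}

\title[Tangencies and Finiteness for Dissipative Diffeomorphisms]{Homoclinic Tangencies and Finiteness for\\ Dissipative Diffeomorphisms of the Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for area-contracting $C^4$-diffeomorphisms of the disk in a H\"older topology $C^{1+\alpha}$, $\alpha>0$. Either the map is a limit of maps with a homoclinic tangency, or each of its periodic orbits of large period is a sink or is homoclinically related to a saddle of bounded period. Hence, away from tangencies, an open and dense set of maps have finitely many homoclinic classes and undergo no bifurcation of periodic orbits. It also follows that every infinitely renormalizable map is accumulated by tangencies. Nothing is assumed about the entropy, the critical set or the strength of the dissipation. The proof rests on {\it a priori} bounds along periodic orbits that hold in the presence of an arbitrary critical set.
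\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The complexity of a smooth map of the interval comes from its critical points. For surface diffeomorphisms, this role is attributed to homoclinic tangencies. Newhouse \cite{N} showed that unfolding a tangency produces open sets of maps in which bifurcations are dense and infinitely many attractors generically coexist. Palis \cite{P} conjectured a converse: every surface diffeomorphism is a $C^r$-limit of hyperbolic maps or of maps with a homoclinic tangency. In particular, away from tangencies, typical maps should have finitely many homoclinic classes, and their periodic orbits should not bifurcate.

Pujals and Sambarino \cite{PS1} proved the conjecture for $r=1$. Their argument changes the derivative along a long periodic orbit, inside arbitrarily small neighborhoods of its points. In any H\"older topology, the cost of such a change depends on how closely the orbit returns to itself, and the argument breaks down.

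What is known for $r>1$ requires additional structure. Dujardin and Lyubich \cite{DL} proved the dichotomy between stability and tangencies in holomorphic families of sufficiently dissipative polynomial automorphisms of $\mathbb C^2$. Buzzi, Crovisier and Sarig \cite{BCS} showed that a $C^\infty$ surface diffeomorphism has finitely many homoclinic classes with entropy above any given positive constant. Crovisier and Pujals \cite{CP2} proved that there are finitely many non-trivial classes when the critical set is non-recurrent and the map is mildly and sufficiently dissipative. The renormalization theory of Crovisier, Lyubich, Pujals and Yang \cite{CLPY, CLPY2, Y} handles a recurrent critical orbit, provided that it is unique and regular.

The goal of this paper is to prove the two consequences of Palis' conjecture mentioned above for all dissipative maps of the disk, in a topology strictly finer than $C^1$.

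\subsection{Dissipative diffeomorphisms}

Let $\Omega\subset\bbR^2$ be a Jordan domain. A diffeomorphism $F:\Omega\to F(\Omega)\Subset\Omega$ is {\it dissipative} if $|\Jac F|<1$. It may preserve or reverse the orientation. Taking maxima over the closure of $F(\Omega)$, we set
$$
b:=\max|\Jac F|,\qquad
\vartheta(F):=\frac{\log\max\{\|DF\|,\|(DF)^{-1}\|\}}{\log(1/b)}.
$$
For example, a H\'enon map whose Jacobian has modulus less than $1$ is dissipative on any trapping disk.

\subsection{Homoclinic classes and tangencies}

Two saddles (hyperbolic periodic orbits with one stable and one unstable direction) are {\it homoclinically related} if the unstable manifold of each meets the stable manifold of the other transversally. This is an equivalence relation, and we call its classes {\it homoclinic classes}. A {\it homoclinic tangency} is a non-transverse intersection between the stable and unstable manifolds of a single saddle.

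\begin{defn}
Let $\alpha\in(0,1)$. The map $F$ is {\it $\alpha$-near a tangency} if for every $\epsilon>0$ there is a compactly supported $C^\infty$-diffeomorphism $H$ of $\Omega$ such that $\|H-\Id\|_{C^{1+\alpha}}<\epsilon$ and $F\circ H$ has a homoclinic tangency.
\end{defn}

\subsection{Statements of the main results}

\begin{thmmain}
For every $\vartheta\geq1$ there exists $\alpha>0$ with the following property. Let $F$ be a dissipative $C^4$-diffeomorphism of the disk with $\vartheta(F)\leq\vartheta$. If $F$ is not $\alpha$-near a tangency, then there exists $R_*$ such that every periodic orbit of period at least $R_*$ is either
\begin{enumerate}[i)]
\item a sink whose multipliers have modulus less than $1/2$; or
\item a saddle whose unstable multiplier has modulus at least $4$, and which is homoclinically related to a saddle of period less than $R_*$.
\end{enumerate}
\end{thmmain}

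In the corollaries, $\vartheta$, $\alpha$ and $F$ are as in the Main Theorem.

\begin{cor}[Finiteness or tangency]\label{cor finite}
Suppose that all periodic orbits of $F$ are hyperbolic. Then either $F$ has finitely many homoclinic classes, or it is $\alpha$-near a tangency.
\end{cor}

For $4\leq r\leq\infty$, let $\mathfrak D^r$ be the space of dissipative $C^r$-embeddings $F$ of the closed unit disk into its interior with $\vartheta(F)<\vartheta$. We give it the $C^r$-topology. Let $\mathfrak T\subset\mathfrak D^r$ be the closed set of those maps that are $C^{1+\alpha}$-limits of $C^r$-maps with a homoclinic tangency.

\begin{cor}[Stability or tangency]\label{cor stable}
There is an open and dense subset of $\mathfrak D^r\setminus\mathfrak T$ in which every map has only hyperbolic periodic orbits and finitely many homoclinic classes. In particular, no periodic orbit bifurcates in this set.
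\end{cor}

This is a real counterpart of the theorem of Dujardin and Lyubich.

\subsection{The boundary of chaos}

Following \cite{CLPY}, we call $F$ {\it infinitely renormalizable} if there are Jordan domains $\Omega\Supset\cD^1\Supset\cD^2\Supset\ldots$ and integers $R_1<R_2<\ldots$ such that $F^{R_n}(\cD^n)\Subset\cD^n$ and the sets $F^i(\cD^n)$, $0\leq i<R_n$, are disjoint.

Crovisier, Pujals and Tresser \cite{CPT} proved that mildly dissipative maps on the boundary of zero entropy are infinitely renormalizable, and they asked about the converse. It holds in the $C^1$-topology by \cite{PS2}. In \cite{CLPY} it is obtained in the $C^r$-topology, $r\geq4$, for maps that are mildly dissipative and regularly unicritical. In the $C^{1+\alpha}$-topology, both hypotheses can be dropped.

\begin{cor}\label{cor renorm}
If $F$ is infinitely renormalizable, of any combinatorial type, then it is $\alpha$-near a tangency. In particular, it is a $C^{1+\alpha}$-limit of maps with positive entropy.
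\end{cor}

The exponent $\alpha$ given by our proof is small, of order $1/\vartheta$. Moreover, we do not obtain the full conjecture of Palis in this topology. The following question is left unanswered.

\begin{problem*}
Does a typical map in $\mathfrak D^r\setminus\mathfrak T$ have finitely many sinks, and are its finitely many homoclinic classes uniformly hyperbolic?
\end{problem*}

\subsection{Conventions}

We fix $\vartheta\geq1$ and a map $F$ as in the Main Theorem, and we denote
$$
L:=b^{-\vartheta},\qquad \kappa:=\tfrac1{100}\log(1/b),\qquad q:=b^{2/5},\qquad \beta:=\tfrac1{6\vartheta}.
$$
The attractor $\cA:=\bigcap_nF^n(\Omega)$ is compact and contains all periodic points.

The constants $C$, $c$, $c_0,c_1,\ldots$ are positive and depend only on $F$ and $\vartheta$. The exponents $E,E_1,\ldots$ and $N,N_0,\ldots$ depend only on $\vartheta$. The expression $1\pm t$ stands for any number in $[1-t,1+t]$.

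Periods are always minimal. A periodic orbit $p_i=F^i(p_0)$ of period $R$ is {\it admissible} if it has a multiplier $\lambda$ with $|\lambda|\geq1/2$, and $R$ is so large that $q^R\leq10^{-4}$ and $2^{1/R}qe^{2\kappa}<1$. The other multiplier then has modulus at most $2b^R<|\lambda|$. Both multipliers are real, and we denote the eigendirection of the smaller one at $p_i$ by $E^s_i$.

\section{Outline of the Argument}

\subsection{Regularity factors}

To each point $p_i$ of an admissible orbit we attach a number $K_i\geq1$. It is large when, at times close to $i$, the direction $E^s$ attracts the other directions instead of repelling them. This is what happens when the orbit passes near a critical point in the sense of \cite{CP2}. On a box around $p_i$ whose size is a power of $1/K_i$, the map $F$ fibers over a one-dimensional diffeomorphism. These boxes play the role of the regular charts of \cite{CLPY}. However, we do not assume domination at any definite rate, since a failure of domination only helps us if it is pronounced. We use area contraction instead, after a rescaling in the spirit of \cite{CP1}.

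\subsection{A priori bounds}

Let $\delta$ be the smallest distance between the stable leaves of two nearby points of the orbit. As in Sullivan's smallest interval argument \cite{S, dMvS}, a strip of width comparable to $\delta$ contains a bounded number of points of the orbit, and so do its pullbacks. We pull back such a strip, trimming it whenever it outgrows the charts. The pullbacks have bounded overlap, as in the Denjoy--Schwartz argument of \cite{PS1}. This is enough to sum the cross-ratio distortions, even with weights that are polynomial in $K_i$. It is also enough to show that the trimming costs almost no Koebe space. The outcome is the following alternative.

\subsection{Saturated and unsaturated orbits}

The pullback may reach a width polynomial in $1/K_t$ at some time $t$. We then call the orbit {\it saturated}. For long orbits this forces $K_t$ to be large. The point $p_t$ is then nearly critical and is {\it polynomially isolated} from the rest of its orbit. This is what is needed to turn a small angle into a tangency at a small H\"older cost.

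Otherwise, the return map has bounded distortion on a box containing two points of the orbit. If it is expanding, then the box contains a horseshoe with a shorter periodic orbit. If it is not, then the two points lie on an invariant arc, and the topology of the disk only allows a period doubling.

\subsection{Organization}

Section \ref{sec:charts} constructs the charts. Section \ref{sec:bounds} proves the {\it a priori} bounds. Sections \ref{sec:unsat} and \ref{sec:sat} treat the unsaturated and the saturated orbits respectively. The main results are deduced in Section \ref{sec:proofs}.

\section{Regular Charts along Periodic Orbits}\label{sec:charts}

In Sections \ref{sec:charts}--\ref{sec:sat}, we consider an admissible orbit $(p_i)$ of period $R$. No constant depends on the orbit.

\subsection{Definition of the regularity factors}

For $m\leq n$, let
$$
\omega(m,n):=\frac{|\Jac_{p_m}F^{n-m}|}{\|DF^{n-m}|_{E^s_m}\|}
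\qquad\text{and}\qquad
D(m,n):=\frac{\|DF^{n-m}|_{E^s_m}\|}{\omega(m,n)}.
$$
Thus $\omega$ is the derivative transverse to $E^s$. Both quantities are multiplicative, with $\omega(m,m+R)=|\lambda|$ and $D(m,m+R)<1$. Define
$$
k_i:=\max_{n\geq i}D(i,n)e^{-\kappa(n-i)}
\qquad\text{and}\qquad
K_i:=\max_{m}k_me^{-\kappa|m-i|}.
$$
These sequences are $R$-periodic, and they satisfy
\begin{equation}\label{eq:weights}
1\leq k_i\leq K_i,\qquad e^{-\kappa}\leq\frac{K_{i+1}}{K_i}\leq e^\kappa,\qquad
k_i=\max\{1,e^{-\kappa}D(i,i+1)k_{i+1}\}.
\end{equation}

\subsection{Reduction to dimension one}

\begin{prop}\label{charts}
There is an $R$-periodic sequence of $C^{2+\beta}$-diffeomorphisms $\Phi_i=(x_i,y_i):(\bbR^2,p_i)\to(\bbR^2,0)$ such that the boxes $Q_i:=\Phi_i^{-1}([-1,1]^2)$ lie in $F(\Omega)$, and the following properties hold.
\begin{enumerate}[i)]
\item On $[-1,1]^2$, we have $\Phi_{i+1}\circ F\circ\Phi_i^{-1}(x,y)=(g_i(x),e_i(x,y))$. The $C^{2+\beta}$-norms of $g_i$ and $e_i$ are at most $C$, and
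$$
L^{-3}\leq|g_i'|,\,|\partial_ye_i|\leq L^3,\qquad
|\partial_ye_i|\leq\min\{q,e^{3\kappa}|g_i'|\},\qquad
|\partial_xe_i|\leq1-q.
$$
\item We have $\|D\Phi_i\|\leq CK_i^2$ and $\|D\Phi_i^{-1}\|\leq C$.
\item There are numbers $1\leq Y_i\leq X_i\leq CK_i^2$, with $X_i/Y_i\leq CK_i$, such that the chart
$$
\Theta_i=(\xi_i,\eta_i):=(x_i/X_i,\;y_i/Y_i)
$$
satisfies $\|D^2\Theta_i\|\leq CK_i^3$. Its derivative at $p_i$ is orthogonal and maps $E^s_i$ to the vertical direction.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: linear coordinates.} Take orthonormal coordinates centered at $p_i$ whose second axis is $E^s_i$. Multiply them by
$$
X_i:=AK_i^2k_i^{-1/2}\qquad\text{and}\qquad Y_i:=\epsilon AK_ik_i^{1/2}
$$
respectively, where $\epsilon$ is a small constant and $A\geq\epsilon^{-3}$ is a large one. This linear chart has norm at most $AK_i^2$, and its inverse has norm at most $(\epsilon AK_i)^{-1}$. Let $\tilde F_i=(F^1,F^2)$ be the expression of $F$ in these charts.

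The derivatives of $\tilde F_i$ of orders $2$, $3$ and $4$ are $O(\epsilon^{-2}A^{-1})=O(\epsilon)$. The matrix $D\tilde F_i(0)$ is lower triangular, and its off-diagonal entry is $O(Y_{i+1}/X_i)=O(\epsilon)$. Let $w_i$ and $s_i$ be its diagonal entries. By \eqref{eq:weights},
$$
\Big|\frac{s_i}{w_i}\Big|=D(i,i+1)\frac{k_{i+1}}{k_i}\frac{K_i}{K_{i+1}}\leq e^{2\kappa},\qquad
|s_iw_i|=|\Jac_{p_i}F|\Big(\frac{K_{i+1}}{K_i}\Big)^3\leq be^{3\kappa}.
$$
Hence $|s_i|\leq b^{0.475}$. Since $L^{-2}\leq k_{i+1}/k_i\leq e^\kappa L^2$, the numbers $|w_i|$ and $|s_i|$ lie between $L^{-2}e^{-3\kappa}$ and $L^2e^{3\kappa}$. We claim that
\begin{equation}\label{eq:bunch}
|s_i/w_i|\max\{|w_i|,|s_i|\}^t\leq b^{0.45}\qquad\text{for}\quad1\leq t\leq2+\beta.
\end{equation}
If $|w_i|<|s_i|$, the left side is at most $e^{2\kappa}|s_i|$. Otherwise it equals $|s_i||w_i|^{t-1}$, which is at most $\max\{|s_i|,be^{3\kappa}L^{3\beta}\}\leq b^{0.47}$.

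\smallskip
{\it Step 2: an invariant foliation.} The direction $(a,1)$ at $\tilde F_i(z)$ pulls back to the direction $(\Psi_i(z,a),1)$ at $z$, where
$$
\Psi_i(z,a):=\frac{a\,\partial_yF^2-\partial_yF^1}{\partial_xF^1-a\,\partial_xF^2}.
$$
We have $\Psi_i(0,0)=0$. For $|z|,|a|\leq1$, the function $\Psi_i$ is $O(\epsilon)$-close to $(s_i/w_i)a$ in the $C^3$-topology. Independently of $\epsilon$, fix a smooth function $0\leq\chi\leq1$, supported in the open unit disk and equal to $1$ near $0$, such that $|z||D\chi(z)|\leq b^{-0.02}-1$.

Consider the $R$-periodic sequences of functions $a_i$ supported in the unit disk and vanishing at $0$, with
$$
\|Da_i\|\leq M_1,\qquad\|D^2a_i\|\leq M_2,\qquad[D^2a_i]_\beta\leq M_3,
$$
where $M_j\leq1$. Replace $a_i$ by $\chi\cdot\Psi_i(z,a_{i+1}\circ\tilde F_i)$. The second factor vanishes at $0$, so multiplication by $\chi$ increases its Lipschitz constant by a factor of at most $b^{-0.02}$. By \eqref{eq:bunch} and the chain rule, for small $\epsilon$ the new sequence obeys the bounds
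$$
qM_1+C\epsilon,\qquad qM_2+C(M_1+\epsilon),\qquad qM_3+C(M_1+M_2+\epsilon).
$$
Choosing $M_1$, $M_2$, $M_3=O(\epsilon)$ successively, we get an invariant convex set that is compact in the $C^2$-topology. Schauder's theorem gives a fixed point $(a_i)$.

Let $\hat x_i(z)$ be the abscissa at which the integral curve of $(a_i,1)$ through $z$ meets the horizontal axis. Then $(\hat x_i,y)$ is a diffeomorphism of $\bbR^2$ that is tangent to the identity at $0$ and $O(\epsilon)$-close to it in the $C^{2+\beta}$-topology. Where $\chi=1$, the map $\tilde F_i$ sends integral curves into integral curves. So in the new coordinates it preserves the vertical lines in a square of definite size, and it is $O(\epsilon)$-close to $(w_ix,s_iy)$ there. Dilate this square to $[-1,1]^2$, and absorb the dilation in $A$.

This gives i) and ii). The bound on $D^2\Theta_i$ follows from $(\epsilon AK_i)^{-1}(AK_i^2)^2\leq CK_i^3$.
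\end{proof}

For $i<j$, we denote $g_{i,j}:=g_{j-1}\circ\ldots\circ g_i$. Then $|g_{i,j}'(0)|=\omega(i,j)X_j/X_i$. By i), we have
\begin{equation}\label{eq:vertical}
|e_i(x,y)|\leq q|y|+(1-q)|x|.
\end{equation}
So an orbit that starts in $Q_i$ follows the boxes as long as its abscissa stays in $[-1,1]$.

\subsection{Stable leaves}

Let $W_j:=\Phi_j^{-1}(\{0\}\times[-1,1])$. The points of $W_j$ are forward asymptotic to $p_j$, so distinct points of the orbit have disjoint leaves. A unit vector $v$ tangent to $W_j$ satisfies $\|DF^n(v)\|\leq CK_j^2q^n$.

\begin{lem}\label{lipschitz}
If $v$ is a unit vector tangent to $W_j$ at a point $z\in Q_i$, then
$$
|d\xi_i(v)|\leq CK_i^2K_j^2|\xi_i(z)|.
$$
\end{lem}

\begin{proof}
Let $x:=x_i(z)$. As long as the orbit of $z$ follows the boxes, we have
$$
|g_{i,i+n}'(x)||dx_i(v)|=|dx_{i+n}(DF^n(v))|\leq CK_i^2K_j^2(qe^{2\kappa})^n.
$$
Let $n\geq0$ be the first time at which $|g_{i,i+n}(x)|>(n+2)^{-2}$. Up to that time, the images of $[0,x]$ have bounded total length, so the distortion on $[0,x]$ is bounded. Hence $|g_{i,i+n}'(x)|\geq c(n+2)^{-2}/|x|$, and the claim follows.

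If there is no such time, then $|g_{i,i+n}'(x)|$ is comparable to $|g_{i,i+n}'(0)|$ for all $n$. The latter decays no faster than $2^{-n/R}$. By admissibility, $dx_i(v)=0$.
\end{proof}

For $K\geq1$, let $\rho(K):=c_0K^{-4}$, where $c_0$ is a sufficiently small constant.

\begin{lem}\label{neighbors}
Consider the points $p_i$ with $K_i\leq K$ that lie in a ball of radius $\rho(K)$. Let $B$ be the concentric ball of radius $100\rho(K)$. For these points, the following statements hold.
\begin{enumerate}[i)]
\item We have $B\subset Q_i$. Up to the signs of the coordinates, the derivatives $D\Theta_i$ on $B$ are all $10^{-3}$-close to the same orthogonal map.
\item Along $W_j\cap B$, the function $\xi_i$ varies by a factor $1\pm10^{-3}$.
\item There are real numbers $t_i$ and signs $\varsigma_i$ such that
$$
\xi_i(p_j)=\varsigma_i(1\pm10^{-2})(t_j-t_i).
$$
\end{enumerate}
\end{lem}

\begin{proof}
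By Proposition \ref{charts}, we have $B\subset Q_i$, and $D\Theta_i$ varies by $O(c_0)$ on $B$. Lemma \ref{lipschitz}, applied at $p_j$, shows that the angle between $E^s_i$ and $E^s_j$ is $O(c_0)$. This proves i).

The set $W_j\cap B$ is an arc of length $O(\rho(K))$. Integrating the inequality of Lemma \ref{lipschitz} along it gives ii).

For iii), take a diameter of $B$ orthogonal to one of the directions $E^s_i$. Let $t_j$ be the coordinate at which $W_j$ crosses it. Along this diameter, $\xi_i$ vanishes at $t_i$ and has derivative $\varsigma_i(1\pm 2\cdot10^{-3})$. Now apply ii).
\end{proof}

\section{A Priori Bounds}\label{sec:bounds}

\subsection{Tubes and saturation}

A {\it tube} over an interval of times is a sequence of sizes $\ell_i\in(0,1]$, with $\ell_{i+1}=|g_i'(0)|\ell_i$, that has the following property. For all times $i<j$ in the interval and all $|x|\leq\ell_i$, we have
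$$
g_{i,j}(x)\in[-1,1]\qquad\text{and}\qquad g_{i,j}'(x)=(1\pm d)\,g_{i,j}'(0),
$$
where $d\leq1/100$. The number $d$ is the {\it distortion} of the tube. In the coordinate $\xi_i$, the tube has size $\ell_i/X_i$, and these sizes are transported by $\omega$.

Let $K_*:=\max_iK_i$ and $\rho_*:=\rho(K_*)$. The {\it spacing} of the orbit is
$$
\delta:=\min\Big(\{c_1K_*^{-E_1}\}\cup\{|\xi_i(p_j)|\;:\;0<|p_i-p_j|\leq\rho_*\}\Big),
\qquad E_1:=50\vartheta.
$$
It is positive, because the leaves are disjoint. The constant $c_1$ is taken small enough for the estimates of Step 1 below and of Section \ref{sec:unsat}. The constants $c_4$ and $E$ in the next definition are determined in the proof of Theorem \ref{bounds}.

\begin{defn}\label{def sat}
The orbit is {\it saturated at time $t$} if both of the following hold.
\begin{enumerate}[i)]
\item For some $e\in[t,t+R)$, there is a tube over $[e-3R,e]$, of distortion at most $1/500$, with $\ell_e\leq100\delta X_e$ and $\ell_t\geq c_4K_t^{-E}$.
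\item Every other point of the orbit is at distance at least $c_4K_t^{-E}$ from $p_t$.
\end{enumerate}
The orbit is {\it unsaturated} if there is no such time.
\end{defn}

\begin{thm}[A priori bounds]\label{bounds}
Suppose that the orbit is unsaturated. Then $\delta=|\xi_i(p_j)|$ for some pair with $0<|p_i-p_j|\leq\rho_*$. Moreover, for every $e$ there is a tube over $[e-3R,e]$ with $\ell_e=100\delta X_e$.
\end{thm}

\subsection{Proof of Theorem \ref{bounds}}

We may take $e=0$. Introduce the outer and inner thresholds
$$
\tau_i:=c_2K_i^{-11/\beta}\qquad\text{and}\qquad\sigma_i:=c_3K_i^{-E_3},
$$
where $E_3:=\max\{E_1,11+22/\beta\}$. The constants $c_2\leq L^{-3}$ and $c_3\leq\min\{c_1,c_2\}$ are chosen in Step 3. For $0\leq k\leq3R$, let $u_k:=1/|g_{-k,0}'(0)|$, with $u_0=1$. Set
$$
\Lambda:=10^6,\qquad r_0:=\Lambda\delta X_0,\qquad r:=\min\Big\{r_0,\min_{0\leq k\leq3R}\frac{\sigma_{-k}}{u_k}\Big\}.
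$$
Define intervals containing $0$ by
$$
T_0:=[-r,r]\qquad\text{and}\qquad T_k:=g_{-k}^{-1}(T_{k-1})\cap[-\tau_{-k},\tau_{-k}].
$$
We call $k$ a {\it cut} if $T_k\neq g_{-k}^{-1}(T_{k-1})$. In that case, $|T_k|\geq\tau_{-k}$.

\smallskip
{\it Step 1: the pullbacks contain few points of the orbit.} Consider the points of the orbit that lie within $\rho_*/2$ of $p_0$. By Lemma \ref{neighbors} iii) and the definition of $\delta$, their coordinates $t_j$ are $\delta/1.01$-separated. So at most $3\Lambda$ of them satisfy $x_0(p_j)\in T_0$.

Let $k_0$ be the least integer with $q^{k_0}\leq c\rho_*$, where $c$ is a small constant. Then $L^{3k_0}\leq CK_*^{30\vartheta}$. Hence, for $c_1$ small,
\begin{equation}\label{eq:early}
\sum_{k\leq k_0}|T_k|\leq Cr_0L^{3k_0}\leq Cc_1K_*^{2+30\vartheta-E_1}\leq c\rho_*.
\end{equation}
Define the strips
$$
S_k:=\Phi_{-k}^{-1}\big(T_k\times[-h_k,h_k]\big),\qquad\text{where}\quad
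h_k:=\begin{cases}|T_k|&\text{if }k<k_0,\\ 1&\text{if }k\geq k_0.\end{cases}
$$
By \eqref{eq:vertical} and \eqref{eq:early}, the set $F^k(S_k)$ lies within $\rho_*/2$ of $p_0$, and $x_0\in T_0$ on it. Since $F$ permutes the points of the orbit, each $S_k$ contains at most $3\Lambda$ of them.

\smallskip
{\it Step 2: the weighted total length is bounded.} We claim that
\begin{equation}\label{eq:sum}
\sum_{k=0}^{3R}|T_k|K_{-k}^{-11}\leq C,
\end{equation}
where $C$ does not depend on $c_2$ and $c_3$. By \eqref{eq:early}, we only need to consider $k\geq k_0$.

Fix a power $K$ of $2$, and cover $\cA$ by $CK^8$ balls of radius $\rho(2K)$. Consider the indices $k$ for which $K\leq K_{-k}<2K$ and $p_{-k}$ lies in a given ball. With the notation of Lemma \ref{neighbors}, let
$$
J_k:=t_{-k}+\varsigma_{-k}\frac{T_k}{2X_{-k}}.
$$
If $t_{-l}\in J_k$, then $p_{-l}\in S_k$ by Lemma \ref{neighbors}. Each point of the orbit has at most four indices in $[0,3R]$. So $J_k$ contains its own point $t_{-k}$, and it contains $t_{-l}$ for at most $12\Lambda$ indices $l$.

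It follows that no number $s$ lies in more than $24\Lambda$ of the intervals $J_k$. Indeed, consider those intervals containing $s$ whose own point is on a given side of $s$. The one whose point is farthest from $s$ contains the points of all the others.

Thus $\sum|J_k|\leq C$, and so $\sum|T_k|\leq CK^2$ for each ball. Summing over the balls gives $CK^{10}$. Summing over $K$ gives \eqref{eq:sum}.

\smallskip
{\it Step 3: the Koebe space survives the cuts.} For an interval $T$ with endpoints $t_-<t_+$, let
$$
P_T(x):=\frac1{x-t_-}+\frac1{t_+-x}
$$
be the density of its hyperbolic metric. We have $|(\log P_T)'|\leq P_T$ and $P_T\geq4/|T|$. For $g=g_i$, Taylor's formula gives
$$
\frac{g'(x)}{g(t)-g(x)}=\frac1{t-x}-\frac{g''(x)}{2g'(x)}+O(|t-x|^\beta).
$$
When we subtract these identities for $t=t_+$ and $t=t_-$, the terms in $g''$ cancel. Hence
$$
\Big|\log\frac{P_{g(T)}(g(x))\,|g'(x)|}{P_T(x)}\Big|\leq C|T|^{1+\beta}.
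$$
Since $|T_k|\leq2\tau_{-k}$, the bound \eqref{eq:sum} gives $\sum_k|T_k|^{1+\beta}\leq Cc_2^\beta$. Fix $c_2$ so small that the sum of these errors along the whole pullback is at most $10^{-4}$. Then every map $g_{-k,-j}:T_k\to g_{-k,-j}(T_k)$ is an isometry of the hyperbolic metrics, up to a factor $\exp(\pm10^{-4})$.

A cut at time $k$ increases $P_{T_k}(0)$ by at most $2/\tau_{-k}$. Since $ru_k\leq\sigma_{-k}$, the bound \eqref{eq:sum} gives
$$
\sum_{\text{cuts}}\frac{ru_k}{\tau_{-k}}\leq\sum_k\frac{\sigma_{-k}}{\tau_{-k}^2}|T_k|\leq\frac{Cc_3}{c_2^2}.
$$
Fix $c_3$ so that the right side is at most $1/10$. The quantity $ru_kP_{T_k}(0)$ equals $2$ for $k=0$. It changes only through the above errors and through the cuts. Therefore
$$
ru_kP_{T_k}(0)\leq3\qquad\text{for}\quad0\leq k\leq3R.
$$

Let $\ell_{-k}:=10^{-4}ru_k$. Then $[-\ell_{-k},\ell_{-k}]\subset T_k$, and its points are within hyperbolic distance $4\cdot10^{-4}$ of $0$. Their images under $g_{-k,-j}$ are within hyperbolic distance $5\cdot10^{-4}$ of $0$ in $g_{-k,-j}(T_k)$. Using $|(\log P_T)'|\leq P_T$ in the domain and in the range, we get
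$$
\big|\log\big(g_{-k,-j}'(x)/g_{-k,-j}'(0)\big)\big|\leq11\cdot10^{-4}\qquad\text{for}\quad|x|\leq\ell_{-k}.
$$
So $(\ell_i)$ is a tube of distortion at most $1/500$. It satisfies $\ell_0\leq100\delta X_0$, with equality when $r=r_0$.

\smallskip
{\it Step 4: if $r<r_0$, then the orbit is saturated.} In this case, $ru_k=\sigma_{-k}$ for some $k\leq3R$. Recall that $u_{k-R}=|\lambda|u_k\geq u_k/2$. So there is a time $t\in(-R,0]$ with $\ell_t\geq10^{-4}\sigma_t/8$.

The square $|x_t|,|y_t|\leq\ell_t/200$ lies in $S_{-t}$. Its image under $F^{-t}$ lies within $\rho_*/2$ of $p_0$, and $|\xi_0|<\delta$ on this image. By the definition of $\delta$, the square contains no point of the orbit other than $p_t$. On the other hand, it contains the ball of radius $c\ell_t/K_t^2$ centered at $p_t$. Hence the orbit is saturated at time $t$, for $E:=E_3+2$ and a suitable $c_4$.

Thus, for an unsaturated orbit, we have $r=r_0$ for every choice of the time $e$. This gives the required tubes. Finally, suppose that $\delta=c_1K_*^{-E_1}$. Choosing $e=0$ at a time where $K_0=K_*$, we would get $r_0>\sigma_0\geq r$, a contradiction. So $\delta$ is attained by a pair of points. \qed

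\subsection{Saturation occurs near the critical set}

\begin{lem}\label{deep}
For every $K$ there is $R(K)$ such that an admissible orbit of period at least $R(K)$ can only be saturated at times $t$ with $K_t>K$.
\end{lem}

\begin{proof}
Suppose not. Take a sequence of orbits whose periods tend to infinity, saturated at times $t$ with $K_t\leq K$. Then $\ell_t$ is bounded below. So is the distance from $p_t$ to the rest of its orbit, say by $d>0$.

We claim that $\ell_e\leq C\delta K_*^2$ tends to $0$. Along a subsequence where $K_*\to\infty$, this holds because $\delta\leq c_1K_*^{-E_1}$. Along a subsequence where $K_*$ is bounded, it holds because $\delta\to0$ by the pigeonhole principle. Since $|g_i'|\geq L^{-3}$, it follows that $e-t\to\infty$.

For $0\leq k\leq e-t$ and $|x|\leq\ell_t$, we have $|g_{t,t+k}'(x)|\leq2/\ell_t$. By Proposition \ref{charts} i) and ii), there is a constant $M$, independent of the orbit, such that $\|DF^k\|\leq M$ for $0\leq k\leq e-t$ on a ball of definite radius around $p_t$.

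Passing to a subsequence, we may assume that the points $p_t$ converge. Fix one of them, say $p$, very close to the limit, and let $n$ be its period. Let $p'$ be a much later one, whose period and whose value of $e-t$ both exceed $n$. Then
$$
0<|F^n(p')-p'|\leq(M+1)|p-p'|<d.
$$
This is a contradiction.
\end{proof}

\section{Unsaturated Orbits}\label{sec:unsat}

\subsection{Hyperbolic branches}

Let $\Pi=\Pi_1\times\Pi_2$ be a rectangle, and let $J\subset\Pi_1$ be an interval. A $C^1$-embedding $P=(P_1,P_2)$ of $J\times\Pi_2$ is a {\it branch of $\Pi$} if it satisfies the following conditions.
\begin{itemize}
\item The values of $P_2$ lie in the interior of $\Pi_2$.
\item One vertical side of $J\times\Pi_2$ is mapped strictly to the left of $\Pi$, and the other strictly to the right.
\item We have
$$
|\partial_1P_1|\geq1.9,\qquad|\partial_2P_1|\leq\tfrac1{50},\qquad
|\partial_1P_2|\leq\tfrac1{50}|\partial_1P_1|,\qquad|\partial_2P_2|\leq0.6.
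$$
\end{itemize}
A branch preserves the horizontal cone of slope $1/10$, and its inverse preserves the vertical cone of slope $1/10$. So the usual graph transform (see \cite[Chapter 6]{KH}) gives the following.

\begin{lem}\label{branch}
A branch $P$ has a unique fixed point, which is a saddle. This saddle has an unstable arc that is a graph over $\Pi_1$, and a stable arc that is a graph over $\Pi_2$. Both arcs lie in $\Pi$ and have slope at most $1/10$. The map $P^{-1}$ preserves the unstable arc and contracts its first coordinate by a factor of at most $3/5$. The map $P$ preserves the stable arc and contracts its second coordinate by a factor of at most $3/4$.
\end{lem}

In particular, the fixed points of two branches of the same rectangle are homoclinically related.

We will also use the following formula. Along an orbit that follows the boxes from time $i$ to time $n$, the image of the horizontal direction has slope
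\begin{equation}\label{eq:slope}
\frac{dy_n}{dx_n}=\sum_{j=1}^{n-i}\frac{\partial_xe_{n-j}\cdot\partial_ye_{n-j+1}\cdots\partial_ye_{n-1}}{g_{n-j}'\cdots g_{n-1}'}.
\end{equation}
By Proposition \ref{charts} i), the $j$th term has modulus at most $Ce^{3\kappa j}$. Inside a tube, it also has modulus at most $Cq^j\ell_{n-j}/\ell_n\leq Cq^j/\ell_n$.

For the rest of this section, the orbit is unsaturated. By Theorem \ref{bounds} and Lemma \ref{neighbors}, after a shift of the indices there is $0<n<R$ such that
\begin{equation}\label{eq:pair}
|p_0-p_n|\leq\rho_*\qquad\text{and}\qquad|\xi_0(p_n)|,\;|\xi_n(p_0)|\leq1.03\,\delta.
\end{equation}
Let $\nu:=\omega(0,n)$. Exchanging the roles of the two points replaces $n$ by $R-n$ and $\nu$ by $|\lambda|/\nu$.

\subsection{The expanding case}

\begin{prop}\label{expanding}
If the orbit is unsaturated and $|\lambda|\geq4$, then it is homoclinically related to a saddle of smaller period.
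\end{prop}

\begin{proof}
We may assume that $\nu\geq2$. The tube ending at time $n$ has $\xi_0$-size $100\delta/\nu$ at time $0$. So on the rectangle $|\xi|\leq20\delta/\nu$, $|\eta|\leq10\rho_*$, we can write
$$
\Theta_n\circ F^n\circ\Theta_0^{-1}(\xi,\eta)=(G(\xi),V(\xi,\eta)),\qquad|G'|=(1\pm0.01)\nu.
$$
Since $\ell_n\geq\delta$, the slope \eqref{eq:slope} is at most
$$
C\sum_j\min\{e^{3\kappa j},q^j/\delta\}\leq C\delta^{-1/10}.
$$
Multiplying by $X_n/Y_n\leq CK_*$, we get $|\partial_\xi V|\leq\delta^{-1/3}|G'|$.

While the image stays in the ball $B$ of Lemma \ref{neighbors}, both charts are nearly isometric. So area contraction gives $|\partial_\eta V|\leq1.01/|G'|\leq0.52$. Integrating along segments from the origin, we see that the image does stay in $B$, and that
$$
|G|\leq21\delta\qquad\text{and}\qquad|V|\leq5.2\rho_*+21\delta^{2/3}\leq6\rho_*.
$$

Consider the transition $\Theta_0\circ\Theta_n^{-1}$ on the rectangle $|\xi_n|\leq21\delta$, $|\eta_n|\leq6\rho_*$. By Lemma \ref{neighbors} i), its derivative is $0.01$-close to a diagonal matrix with entries of modulus $1$. On $W_n$, we have $|\xi_0|\leq1.04\delta$, and so $|\partial\xi_0/\partial\eta_n|\leq CK_*^4\delta$ by Lemma \ref{lipschitz}. The second derivatives of the transition are at most $CK_*^3$. Hence, on the whole rectangle,
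$$
|\partial\xi_0/\partial\eta_n|\leq CK_*^4\delta\leq\delta^{9/10}.
$$

Let $P$ be the expression of $F^n$ in the coordinates $(\xi_0,\delta^{1/2}\eta_0)$. The above estimates give
$$
\begin{aligned}
|\partial_1P_1|&\geq(0.99-\delta^{1/2})|G'|\geq1.9,&\qquad|\partial_2P_1|&\leq\delta^{2/5},\\
|\partial_1P_2|&\leq2\delta^{1/6}|G'|,&|\partial_2P_2|&\leq0.53.
\end{aligned}
$$
The image lies in $\{|\eta_0|<8\rho_*\}$. The two vertical sides are mapped to $\{|\xi_0|>18\delta\}$, with opposite signs. So $P$ is a branch of the rectangle $|\xi_0|\leq10\delta$, $|\eta_0|\leq10\rho_*$.

The same argument applies to $F^R$, with $|\lambda|$ in place of $\nu$ and with trivial transition. It gives a second branch, whose fixed point is $p_0$. By Lemma \ref{branch}, $p_0$ is homoclinically related to a saddle fixed by $F^n$, and $n<R$.
\end{proof}

\subsection{The neutral case}

\begin{lem}\label{three}
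The attractor $\cA$ contains no Jordan curve. No arc in $\cA$ contains three points of the same periodic orbit.
\end{lem}

\begin{proof}
The disk bounded by a Jordan curve in $\cA$ would lie in each of the simply connected domains $F^k(\Omega)$. This is impossible, since their areas tend to $0$. Thus, two points $u,v\in\cA$ are joined by at most one arc $[u,v]\subset\cA$.

Suppose that an arc contains three points of an orbit $O$. Iterating it, we see that every point of $O$ is interior to an arc with endpoints in $O$. Among the arcs with endpoints in $O$, let $[x,y]$ contain the largest number of points of $O$. The point $y$ is interior to some arc $[u,v]$ with $u,v\in O$. Since $[u,v]\subset[u,x]\cup[x,v]$, we may assume that $y\in[x,v]$. Then $[x,v]$ contains more points of $O$ than $[x,y]$, a contradiction.
\end{proof}

\begin{prop}\label{neutral}
If the orbit is unsaturated and $|\lambda|<4$, then $\lambda>0$ and $R$ is even. Moreover, there is a periodic orbit of period $R/2$ with a multiplier in $[-2.1,-0.7]$.
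\end{prop}

\begin{proof}
We may assume that $\nu\leq2$. Consider the tube ending at time $n$. At time $0$, it has $\xi_0$-size at least $50\delta$. Applying $F^n$ to $p_n\in Q_0$ and using \eqref{eq:pair}, we find that $p_{2n}\in Q_n$ and $|\xi_n(p_{2n})|\leq3\delta$.

At time $n-R$, the tube has $\xi_n$-size more than $25\delta$. So on the strip $|\xi_n|\leq25\delta$ of $Q_n$, which contains $p_0$, $p_n$ and $p_{2n}$, we have
$$
\Phi_n\circ F^R\circ\Phi_n^{-1}(x,y)=(G(x),V(x,y)),
$$
with $G'=(1\pm0.01)\lambda$, $|V|\leq1$ and $|\partial_yV|\leq q^R$.

Distinct fixed points of this map have distinct abscissas. So the monotone map $G$ has at least two fixed points, and $\lambda>0$. Let $J$ be the smallest interval containing the abscissas of $p_0$, $p_n$ and $p_{2n}$. Then $G$ is a homeomorphism of $J$, and the fibers are contracted. Hence the maximal invariant set over $J$ is the graph of a continuous function. It is an arc $\gamma=F^R(\gamma)\subset\cA$ containing $p_0$, $p_n$ and $p_{2n}$. By Lemma \ref{three}, we have $p_{2n}=p_0$. Thus $n=R/2$ and $\gamma=[p_0,p_n]$.

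By the uniqueness of arcs, $F^n$ maps $\gamma$ onto itself and exchanges its endpoints. So it has a fixed point $z\in\gamma$. The vertical segment through $z$ is the local strong-stable manifold of $z$. The other multiplier $\lambda'$ of $F^n$ at $z$ satisfies
$$
(\lambda')^2=G'(x_n(z))\in[0.495,4.04].
$$
It is negative, because $F^n$ exchanges the two halves of $\gamma$, and these lie on opposite sides of the strong-stable manifold.

It remains to show that the period $n'$ of $z$ equals $n$. Since $\cA$ contains no Jordan curve, the finitely many arcs $F^{jn'}(\gamma)$ through $z$ form a finite tree. We count the points of the orbit on this tree among its vertices. The map $F^{2n'}$ preserves the tree and the orientation of the plane. It also preserves the germ of each half of the strong-stable manifold of $z$, and these germs meet the tree only at $z$. As it respects the cyclic order at $z$, it preserves every edge at $z$. Proceeding from vertex to vertex in the same way, we see that it fixes every vertex. In particular, it fixes $p_0$. Hence $R$ divides $2n'$, and $n'=n$.
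\end{proof}

\section{Saturated Orbits}\label{sec:sat}

\begin{thm}[Creation of a tangency]\label{tangency}
There exists $\alpha=\alpha(\vartheta)>0$ such that the following holds. Suppose that an admissible orbit is saturated at a time $t$ with $K_t$ sufficiently large. Then there is a compactly supported $C^\infty$-diffeomorphism $H$ of $\Omega$ such that
$$
\|H-\Id\|_{C^{1+\alpha}}\leq CK_t^{-1/10},
$$
and $F\circ H$ has a homoclinic tangency.
\end{thm}

\begin{proof}
The perturbation consists of two shears. The first one makes the incoming curves almost tangent to the stable leaves. The second one folds them.

\smallskip
{\it Step 1: the critical passage.} By the definition of $K_t$, there are times $m<n$ such that
$$
D:=D(m,n)=K_te^{\kappa(|m-t|+n-m)}\geq K_t.
$$
Since $D(i,i+R)<1$ and the cocycle is periodic, the maximality of this pair gives $n-m<R$ and $|m-t|\leq R/2$. Moreover,
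$$
L^{|m-t|+n-m}\leq D^{100\vartheta}\qquad\text{and}\qquad K_m,K_n\leq D.
$$
As $D$ is large, we absorb constants into powers of $D$. Transporting Definition \ref{def sat} from the time $t$ to the times $m$ and $n$, we find an exponent $N_0$ with the following two properties.
\begin{enumerate}[a)]
\item Each of $p_m$ and $p_n$ is at distance at least $D^{-N_0}$ from all other points of the orbit.
\item There is a tube over $[n-R,n]$ with $\ell_n=D^{-N_0}$.
\end{enumerate}
To obtain b) when $n\leq t$, shrink the given tube. When $n>t$, shrink it and then continue it from $t$ to $n$. For $N_0$ large, the added intervals have total length at most $1/D$, so they add a negligible distortion.

Choose exponents $N_0\ll N_1\ll N_2\ll N_3$. Fix a smooth function $\chi$ that equals $1$ on $[-1,1]^2$ and vanishes outside $[-2,2]^2$.

\smallskip
{\it Step 2: the first shear.} Let $\rho_1:=D^{-N_1}$ and $\varsigma\in\{-1,1\}$. In the chart $\Theta_m$, define
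$$
H_1(\xi,\eta):=\big(\xi,\;\eta+\varsigma D^{-1/4}\,\xi\,\chi(\xi/\rho_1,\eta/\rho_1)\big).
$$
Near $p_m$, replacing $F$ by $F\circ H_1$ does not change $g_m$. It replaces $e_m(x,y)$ by $e_m(x,y+\gamma x)$, where $\gamma:=\varsigma D^{-1/4}Y_m/X_m$.

Consider the orbits of $F\circ H_1$ that start at time $n-R$ at a point $(x,y)$ of the tube with $|g_{n-R,n}(x)|\leq D^{-N_2}$ and $|y|\leq D^{-N_2}$. By b) and \eqref{eq:vertical}, their coordinates are at most
$$
r_2:=CD^{N_0-N_2}\ll\rho_1
$$
at all times in $[n-R,n]$. So at time $j$ they are within $Cr_2$ of $p_j$. By a), they meet the support of $H_1$ only at time $m$, and $H_1$ is linear there.

Let $S$ be the slope \eqref{eq:slope} along the periodic orbit, from time $n-R$ to time $n$, measured in the chart $\Theta_n$. The shear changes $S$ by a term of modulus $D^{-1/4}D(m,n)=D^{3/4}$, whose sign is controlled by $\varsigma$. So we can choose $\varsigma$ such that
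$$
D^{3/4}\leq|S|\leq CK_n/\ell_n\leq D^{N_0+2}.
$$
Now pass from the periodic orbit to any of the orbits above. Each factor $\partial_ye_i$ and $g_i'$ in \eqref{eq:slope} changes by a relative amount $O(r_2)$, and each factor $\partial_xe_i$ changes by $O(r_2)$. So the slope changes by at most
$$
CK_n\ell_n^{-1}\sum_jq^j\,jr_2\,e^{Cjr_2}\leq1.
$$

Let $r:=D^{-N_3}$, and use the coordinates $(\xi,v):=(\xi_n,\eta_n/S)$. For $|\lambda\xi|\leq r$ and $|v|\leq r$, we have shown that $(F\circ H_1)^R(\xi,v)=(G(\xi),V(\xi,v))$, where
\begin{equation}\label{eq:return}
G'=(1\pm0.01)\lambda,\qquad\partial_\xi V=(1\pm0.01)G',\qquad|\partial_vV|\leq q^R\leq10^{-4}.
\end{equation}

\smallskip
{\it Step 3: the second shear.} Fix a smooth function $0\leq\phi\leq1$ that is supported in the interior of $I:=[0.004,0.005]$ and attains the value $1$. For $a\in[0,1]$, let
$$
\psi_a(v):=100v-ar\phi(v/r).
$$
In the chart $\Theta_n$, define
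$$
H_{2,a}(\xi,\eta):=\Big(\xi+\psi_a(\eta/S)\,\chi\Big(\frac\xi{Sr},\frac\eta{Sr}\Big),\;\eta\Big).
$$
Its support has size $O(|S|r)\ll\rho_1$. By a), the orbits of Step 2 do not meet it at the intermediate times.

The map $F\circ H_1\circ H_{2,a}$ is conjugate to $H_{2,a}\circ F\circ H_1$. For $|\lambda\xi|\leq r/50$ and $|v|\leq r$, the $R$th iterate of the latter is
$$
P_a(\xi,v)=\big(G(\xi)+\psi_a(V(\xi,v)),\;V(\xi,v)\big).
$$
By \eqref{eq:return}, the map $P_0$ is a branch of the square $|\xi|,|v|\leq r$, with fixed point $0$. Let $v=u(\xi)$ and $\xi=s(v)$ be its unstable and stable arcs. Along the preimage of the unstable arc, we have $dV=(1\pm0.011)\,dG$. Hence
$$
1/102\leq u'\leq1/100,\qquad\text{while}\qquad|s(v)|\leq|v|/10.
$$

Consider the parts of these two arcs on which $v\in rI$. On the unstable part, we have $0.4r\leq\xi\leq0.51r$. By Lemma \ref{branch}, all backward iterates of the unstable part, and all forward iterates of the stable part, satisfy $|v|<0.004r$. So they are not affected by the parameter $a$. Therefore, for every $a$, the curves
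$$
\xi=u^{-1}(v)-ar\phi(v/r)\qquad\text{and}\qquad\xi=s(v),\qquad v\in rI,
$$
lie in the unstable and the stable manifold of the saddle $0$ of $P_a$ respectively.

The difference of these two functions is positive on $rI$ when $a=0$. It is positive at the endpoints of $rI$ for all $a$. It is negative somewhere when $a=1$. At the first parameter $a$ for which it vanishes, it has an interior minimum equal to zero. This is a homoclinic tangency.

\smallskip
{\it Step 4: the size of the perturbation.} In their respective charts, $H_1$ and $H_{2,a}$ are $CD^{-1/4}$-close to the identity in the $C^1$-topology, and their second derivatives are bounded by a power of $D$. On their disjoint supports, the charts are nearly isometric and have second derivatives at most $CD^3$. So for some exponent $N$, the map $H:=H_1\circ H_{2,a}$ satisfies
$$
\|H-\Id\|_{C^1}\leq CD^{-1/4}\qquad\text{and}\qquad\|D^2H\|\leq D^N.
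$$
By interpolation,
$$
\|H-\Id\|_{C^{1+\alpha}}\leq CD^{-(1-\alpha)/4+\alpha N}\leq CD^{-1/10}
\qquad\text{for}\quad\alpha:=\frac1{10N+3}.
$$

Lastly, $H$ is only $C^{2+\beta}$, because the charts are. Define the shears instead in $C^\infty$-charts that are sufficiently $C^2$-close to $\Theta_m$ and $\Theta_n$. The above bounds persist. The saddle and the two compact arcs of Step 3 move $C^1$-slightly, and still depend continuously on $a$. So the three sign conditions persist, and the smooth family also has a tangency for some $a$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of the Main Theorem]
Let $\alpha$ be given by Theorem \ref{tangency}, and suppose that $F$ is not $\alpha$-near a tangency. Then the factors $K_t$ at times of saturation are bounded over all admissible orbits. By Lemma \ref{deep}, there exists $R_*$ such that every orbit of period at least $R_*/2$ with a multiplier of modulus at least $1/2$ is admissible and unsaturated.

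Consider an orbit of period $R\geq R_*$ that is not of type i). Suppose that $|\lambda|<4$. Proposition \ref{neutral} gives an orbit of period $R/2$ with a multiplier in $[-2.1,-0.7]$. That orbit is also admissible and unsaturated. Applying Proposition \ref{neutral} to it, we find that its multiplier is positive, a contradiction.

Hence $|\lambda|\geq4$. By Proposition \ref{expanding}, the orbit is homoclinically related to a saddle of smaller period. If that period is still at least $R_*$, we repeat the argument. After finitely many steps, we reach a saddle of period less than $R_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor finite}]
Hyperbolic periodic points of a given period are isolated, and $\cA$ is compact. So there are finitely many orbits of period less than $R_*$. By the Main Theorem, every homoclinic class contains one of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor stable}]
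The open set $\mathfrak U:=\mathfrak D^r\setminus\mathfrak T$ is a Baire space. Let $\mathfrak E_k\subset\mathfrak U$ consist of the maps that have no hyperbolic orbit of period at least $k$ with a multiplier of modulus in $(1/2,4)$. This set is closed, since hyperbolic orbits persist. By the Main Theorem, the sets $\mathfrak E_k$ cover $\mathfrak U$. Hence the union of their interiors is dense in $\mathfrak U$.

A non-hyperbolic orbit can be made hyperbolic by an arbitrarily small perturbation, keeping a multiplier of modulus close to $1$. So in the interior of $\mathfrak E_k$, all orbits of period at least $k$ are hyperbolic. By the Kupka--Smale theorem, the orbits of period less than $k$ are hyperbolic on an open and dense subset of this interior. Take the union of these subsets over $k$, and apply Corollary \ref{cor finite}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor renorm}]
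Suppose that $F$ is not $\alpha$-near a tangency, and choose $n$ with $R_n\geq R_*$. Every periodic point in the cycle of $\cD^n$ has a period that is a multiple of $R_n$.

The map $F^{R_{n+1}}$ sends the closure of $\cD^n$ into $\cD^n$. It has a fixed point in each of the $R_{n+1}/R_n\geq2$ disjoint disks $F^{jR_n}(\cD^{n+1})$. The Lefschetz number of a disk is $1$, and a hyperbolic sink has index $1$. So not all of its fixed points in $\cD^n$ are hyperbolic sinks.

By the Main Theorem, $\cD^n$ contains a saddle that is homoclinically related to a saddle $p'$ of period less than $R_*$. The unstable manifold of the first saddle stays in the cycle of $\cD^n$, and it meets the stable manifold of $p'$. Since this cycle is trapping, it contains $p'$. So the period of $p'$ is at least $R_n$, a contradiction.

For the last statement, recall that a homoclinic tangency can be unfolded into a transverse homoclinic intersection by an arbitrarily small smooth perturbation. Such an intersection gives positive entropy.
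\end{proof}

\end{document}
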